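# The possible numbers of closed characteristics on a compact convex hypersurface

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every n ≥ 3, we show that the possible numbers of closed characteristics on a C³ compact strictly convex hypersurface in ℝ²ⁿ are exactly n, n+1, n+2, … and ∞. This disproves the n‑or‑∞ conjecture and the irrational ellipticity conjecture of Wang, Hu and Long, as they stated them, for every n ≥ 3. The examples are of class C^{2n−3,α} for any α < 1, and are C^∞ outside finitely many circles.

## 1. Introduction

For k ≥ 2, let 𝓗ᵏ(2n) be the set of compact Cᵏ hypersurfaces Σ ⊂ ℝ²ⁿ that bound a convex neighbourhood of 0 and have positive definite second fundamental form. Let 𝒯(Σ) be the set of geometrically distinct closed characteristics on Σ. A closed characteristic is *irrationally elliptic* if its linearized Poincaré map is diagonalizable, its eigenvalues lie on the unit circle, and none of them is a root of unity.

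### Previous results

Long and Zhu [LZ] proved #𝒯(Σ) ≥ [n/2]+1. For Σ ∈ 𝓗³(2n), Wang [W] improved this to [(n+1)/2]+1. He also found [n/2]+1 non-hyperbolic closed characteristics when 𝒯(Σ) is finite.

Çineli, Ginzburg and Gürel [CGG1] proved #𝒯(Σ) ≥ n for C^∞ convex, and more generally dynamically convex, hypersurfaces. Irrational ellipsoids attain this bound. In the same setting, if 𝒯(Σ) is finite, then no orbit is hyperbolic [CGGM] and at least two are irrationally elliptic ([CGG2]; see also [LLW], [DQ]).

Since the bound n cannot be raised, the remaining question is which numbers above it occur. For n = 2 the only values are 2 and ∞ [HWZ]. Wang, Hu and Long [WHL, Conjectures 1.5 and 1.6] conjectured that for every n ≥ 2:

* **(C1)** {#𝒯(Σ) : Σ ∈ 𝓗³(2n)} = {n, ∞}.
* **(C2)** If Σ ∈ 𝓗³(2n) and 𝒯(Σ) is finite, then all closed characteristics on Σ are irrationally elliptic.

For n ≥ 3, the best results towards (C1) assume smoothness and non-degeneracy. A finite value of #𝒯(Σ) is then at most 2n−3 [CGG2], and it equals n if Σ = −Σ [CGG1]. To my knowledge, no example with n < #𝒯(Σ) < ∞ was known.

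### New results

**Main Theorem.** *Let n ≥ 3 and 2 ≤ k ≤ 2n−3; in particular, k = 3 is always allowed. Then*

$$\{\#\mathcal T(\Sigma):\Sigma\in\mathcal H^k(2n)\}=\{n,n+1,n+2,\dots\}\cup\{\infty\}.$$

The round sphere gives the value ∞. The rest follows from Theorems A and B.

**Theorem A.** *Let n ≥ 3, N ≥ n and 0 < α < 1. Arbitrarily C^{2n−3,α}-close to a round sphere in ℝ²ⁿ there is a strictly convex hypersurface Σ of class C^{2n−3,α} with exactly N closed characteristics. Moreover:*

1. *Σ is invariant under the Hopf circle action. In particular Σ = −Σ.*
2. *Exactly n of the closed characteristics are irrationally elliptic. The other N−n have the identity as their linearized Poincaré map.*
3. *Σ is C^∞ outside these N−n circles.*

Thus (C1) and (C2) are false for every n ≥ 3, even for centrally symmetric hypersurfaces.

**Theorem B.** *Let n ≥ 2 and Σ ∈ 𝓗²(2n), with 𝒯(Σ) finite. Then Σ carries n closed characteristics γ₁,…,γₙ, with minimal periods τⱼ and mean indices î(γⱼ), such that:*

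1. *τⱼ/τₗ is irrational for j ≠ l, and î(γⱼ)/τⱼ is independent of j. Hence at least n−1 of them have irrational mean index and are non-hyperbolic.*
2. *At least ϱ of them are irrationally elliptic, where ϱ = dim_ℚ span_ℚ{1/τ₁,…,1/τₙ} ≥ 2.*

Theorem B contains both theorems of [W]. For C^∞ hypersurfaces, part 1 is essentially in [CGG1], and part 2 with 2 in place of ϱ is in [CGG2]. Its new content is the bound ϱ and the finite regularity, which the Main Theorem requires. The principal new result is Theorem A. Its proof also gives the following.

**Corollary C.** *Let m ≥ 2, N ≥ m+1 and 0 < α < 1. There is an autonomous Hamiltonian of class C^{2m−1,α} on ℂPᵐ whose time-one map has exactly N periodic points, all of them fixed.*

So in this regularity the Hofer–Zehnder conjecture fails if fixed points are counted geometrically. Shelukhin [Sh] proved it for smooth maps with a homological count.

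I do not settle the C^∞ or the non-degenerate versions of (C1) and (C2).

Sections 2 and 3 prove Theorem A and Corollary C by an elementary construction. Section 4 proves Theorem B and has independent notation.

## 2. A Hamiltonian with one rest point and no other periodic orbit

Let m ≥ 2, 𝕋ᵐ = ℝᵐ/ℤᵐ and ω = (1, 2^{1/m}, …, 2^{(m−1)/m}). For 0 ≠ k ∈ ℤᵐ, the number k·ω is a non-zero algebraic integer whose conjugates are O(|k|). Its norm has modulus at least 1, so

$$|k\cdot\omega|\ge c\,|k|^{1-m}.\tag{2.1}$$

On 𝕋ᵐ×ℝᵐ we use Hamilton's equations θ̇ = ∂K/∂I, İ = −∂K/∂θ.

**Proposition 2.1.** *For 0 < α < 1 there is K ∈ C^{2m−1,α}(𝕋ᵐ×ℝᵐ) such that:*

1. *K = ω·I outside a compact set.*
2. *K is C^∞ away from (0,0), and its (2m−1)-jet at (0,0) vanishes.*
3. *Its flow has no rest point other than (0,0), and no non-constant periodic orbit.*

On the torus I = 0 we slow down the linear flow until it stops at one point, as in Stepanoff's classical flows [St]. We fill the rest of phase space with invariant tori, all of frequency exactly ω. Finally, a symplectic change of variables, singular at the rest point, improves the regularity.

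### 2.1. Coordinates and weights

Write θ = tω + (0,x) with x ∈ ℝ^{m−1}, and put y = ω·I and z = (I₂,…,Iₘ). Then I·dθ = y dt + z·dx, so ξ = (t,x,y,z) are canonical coordinates near (0,0). The vector fields ∂ₜ = ω·∂_θ and ∂ₓ are globally defined. Set

$$b=\frac{1-\alpha}{m}<\frac12,\qquad a=m(2-b)=2m-1+\alpha,\qquad Q=1+(m-1)(2-b)=a-1+b.$$

Give t, x, y, z the weights 1, 2−b, 1, b, and let ⟨μ⟩ denote the weighted length of a multi-index μ. Define

$$d_s(t,x)=(st,s^{2-b}x),\qquad D_s\xi=(st,s^{2-b}x,sy,s^bz),$$

$$[\xi]=|t|+|x|^{1/(2-b)}+|y|+|z|^{1/b}.$$

Fix a small open ball O about 0 in the (t,x)-coordinates, embedded in 𝕋ᵐ. Put ‖θ‖ = inf{s : θ ∈ dₛO} for θ ∈ O, and ‖θ‖ = 1 otherwise. Near 0 this is comparable to |t| + |x|^{1/(2−b)}.

For ψ ∈ C_c^∞(O) and 0 < s ≤ 1, put ψₛ = s^{−Q} ψ∘dₛ⁻¹. This is a function on 𝕋ᵐ with the same integral as ψ. It vanishes near θ if s ≤ ‖θ‖.

### 2.2. A small divisor estimate

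**Lemma 2.2.** *Let ψ ∈ C_c^∞(O) have integral zero. The mean-zero solution Wₛ of ∂ₜWₛ = ψₛ on 𝕋ᵐ is smooth in (s,θ), and*

$$|\partial_{t,x}^\mu(s\partial_s)^lW_s|\le C_{\mu,l}\,s^{1-Q-\langle\mu\rangle}.$$

*Proof.* Existence and smoothness follow from (2.1) by Fourier series. The function ∂^μ(s∂ₛ)ˡψₛ equals s^{−⟨μ⟩}ψ′ₛ for another ψ′ of the same kind. So it suffices to treat μ = 0, l = 0. Put R = s^{b−2} and Λ = R^{m−1} = s^{1−Q}.

By (2.1), the numbers k·ω with |k| ≤ X, including 0, are c(2X)^{1−m}-separated. As in Rüssmann [Rü], it follows that

$$\sum_{0<|k|\le X}|k\cdot\omega|^{-2}\le CX^{2m-2}.$$

For any g ∈ C_c^∞(O), the k-th Fourier coefficient of gₛ is ĝ(s k·ω, k₂/R, …, kₘ/R). Since s ≥ 1/R, it is O((1+|k|/R)^{−2m}). Summing over dyadic shells gives

$$\sum_{k\ne0}\frac{|\widehat{g_s}(k)|}{|k\cdot\omega|^2}\le C_g\Lambda^2.\tag{2.2}$$

Write ν = 2πk·ω and define

$$W'(\theta)=\int_0^\infty e^{-\tau/\Lambda}\psi_s(\theta-\tau\omega)\,d\tau.$$

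The functions Wₛ and W′ are obtained from ψₛ by the Fourier multipliers 1/(iν) and 1/(iν+Λ⁻¹). These differ by at most 1/(Λν²). Hence |Wₛ−W′| ≤ CΛ by (2.2).

Now choose g ∈ C_c^∞(O) with g ≥ |ψ|. Then

$$|W'(\theta)|\le\int_{\mathbb R}e^{-|\tau|/\Lambda}g_s(\theta-\tau\omega)\,d\tau.$$

The multiplier on the right is 2Λ/(1+Λ²ν²). It equals 2Λ for k = 0 and is at most 2/(Λν²) otherwise. So |W′| ≤ CΛ, again by (2.2). ∎

### 2.3. A family of densities

**Lemma 2.3.** *There are smooth functions ρᵣ(θ) > 0 and Uᵣ(θ) of (r,θ) ∈ (0,∞)×𝕋ᵐ with the following properties, where Vᵣ = ∂ₓUᵣ.*

* **(a)** *∂ₜUᵣ = ρᵣ − 1. For r ≥ 1 we have ρᵣ = 1 and Uᵣ = 0.*
* **(b)** *There is a smooth ρ₀ > 0 on 𝕋ᵐ∖{0} such that ρᵣ(θ) = ρ₀(θ) whenever r ≤ ‖θ‖.*
* **(c)** *For r ≤ 1 and λ = max(r,‖θ‖),*
$$\rho_r\ge c\lambda^{1-a},\qquad|\partial^\mu_{t,x}(r\partial_r)^l\rho_r|\le C_{\mu,l}\lambda^{1-a-\langle\mu\rangle}.$$
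* **(d)** *r∂ᵣρᵣ ≥ −Qρᵣ.*
* **(e)** $|\partial^\mu_{t,x}(r\partial_r)^lV_r|\le C_{\mu,l}\,r^{b-a-\langle\mu\rangle}$.

*Proof.* Choose φ ∈ C_c^∞(O), non-negative and of integral 1, which is a non-increasing function of t²+|x|². Put

$$\psi=Q\varphi+t\partial_t\varphi+(2-b)x\cdot\partial_x\varphi.$$

Then ψₛ = −s∂ₛφₛ, ∫ψ = 0 and ψ ≤ Qφ. Let Wₛ be as in Lemma 2.2. Let χ ≥ 0 be smooth, equal to 1 on (0,½] and to 0 near [1,∞). For a small η > 0 define

$$\rho_r=1+\eta\int_r^\infty\chi(s)s^{b-1}\psi_s\,ds,\qquad U_r=\eta\int_r^\infty\chi(s)s^{b-1}W_s\,ds.$$

Apart from positivity, (a) and (b) are immediate.

Only s ≥ λ contributes to ρᵣ(θ), and |∂^μψₛ| ≤ Cs^{−Q−⟨μ⟩}. Since b−Q = 1−a < 0, integration gives the upper bounds in (c) for l = 0. For l ≥ 1, use r∂ᵣρᵣ = −ηχ(r)rᵇψᵣ, which vanishes near θ unless λ = r. Property (e) follows in the same way from Lemma 2.2, because b+1−Q−(2−b) = b−a < 0.

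Integration by parts gives

$$\rho_r=1+\eta\chi(r)r^b\varphi_r+\eta\int_r^\infty\big(\chi's^b+b\chi s^{b-1}\big)\varphi_s\,ds.$$

The integral containing χ′ is uniformly bounded. So for small η,

$$\rho_r\ge\tfrac12+\eta\chi(r)r^b\varphi_r+\eta b\int_r^\infty\chi s^{b-1}\varphi_s\,ds.\tag{2.3}$$

This proves positivity. It also proves (d), since r∂ᵣρᵣ ≥ −Qηχ(r)rᵇφᵣ.

Finally, φ is positive near 0. So there is C₀ > 1 such that φₛ(θ) ≥ cs^{−Q} for C₀λ ≤ s ≤ 1. If λ ≤ 1/(4C₀), integrating over [C₀λ, 2C₀λ] in (2.3) gives ρᵣ ≥ cλ^{1−a}. For larger λ, use ρᵣ ≥ ½. ∎

### 2.4. A first Hamiltonian

Let δ > 0 be small. For a point (θ,I) with I ≠ 0, and for r > 0, put

$$E_r=\frac{y}{\rho_r(\theta)},\qquad w_r=z-E_rV_r(\theta),\qquad F(r)=\Big(\frac{E_r}{\delta r^a}\Big)^2+\frac{|w_r|^2}{r^{2b}}.$$

**Lemma 2.4.** *If δ is small enough, then for every (θ,I) with I ≠ 0 the equation F(r) = 1 has a unique solution. At this solution r∂ᵣF ≤ −b.*

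*Proof.* By (a), F → 0 as r → ∞. If y ≠ 0, then |Eᵣ|/rᵃ ≥ c|y|/r for r ≤ 1, by (c). If y = 0, then F = |z|²/r^{2b}. In both cases F → ∞ as r → 0. So a solution exists.

Write A = Eᵣ/(δrᵃ) and B = wᵣ/rᵇ. Then

$$r\partial_rA=-\Big(a+\frac{r\partial_r\rho_r}{\rho_r}\Big)A,\qquad r\partial_rB=-bB-r^{-b}\,r\partial_r(E_rV_r).$$

By (d), the bracket is at least a−Q = 1−b ≥ b. At a solution we have |Eᵣ| ≤ δrᵃ. So (c) and (e) give |r∂ᵣ(EᵣVᵣ)| ≤ Cδrᵇ, with C independent of δ. Hence at every solution

$$r\partial_rF\le-2b(A^2+|B|^2)+2C\delta\le-b,$$

provided δ ≤ b/(2C). Since the derivative is negative at every solution, the solution is unique. ∎

Fix such a δ and call the solution r(θ,I). It is smooth on {I ≠ 0} by the implicit function theorem.

For fixed r₀ > 0, we have F(r₀) → 0 as I → 0, uniformly in θ. Moreover F(r₀) < 1 implies r(θ,I) < r₀. So r extends continuously by r(θ,0) = 0. Define

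$$K_0(\theta,I)=\frac{y}{\rho_{r(\theta,I)}(\theta)}\quad(I\ne0),\qquad K_0(\theta,0)=0.$$

If (y/δ)²+|z|² ≥ 1, then r ≥ 1, and so K₀ = y = ω·I. By (b),

$$K_0=y/\rho_0(\theta)\quad\text{on the open set }\{r(\theta,I)<\|\theta\|\}.\tag{2.4}$$

This set contains every point (θ,0) with θ ≠ 0. Therefore K₀ is smooth away from (0,0).

**Lemma 2.5.** *On the complement of (0,0), the Hamiltonian vector field of K₀ has no zero and no periodic orbit.*

*Proof.* By (2.4), the field is tangent to {I = 0, θ ≠ 0}, and there θ̇ = ω/ρ₀(θ). This has no zero. It has no closed orbit because ω₂/ω₁ is irrational.

For p ∈ ℝᵐ∖{0}, put E = ω·p and w = (p₂,…,pₘ). Let r(p) be the smooth function defined by (E/(δrᵃ))² + |w|²/r^{2b} = 1, and set

$$u(\theta,p)=E\,U_{r(p)}(\theta).$$

On the Lagrangian torus I = p + ∂_θu(θ,p) we have, with r = r(p),

$$y=E\rho_r(\theta),\qquad z=w+EV_r(\theta).$$

So on this torus I ≠ 0 and r(θ,I) = r(p), and therefore

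$$K_0\big(\theta,\,p+\partial_\theta u(\theta,p)\big)=\omega\cdot p.\tag{2.5}$$

Every point with I ≠ 0 lies on such a torus: take (E,w) = (Eᵣ,wᵣ) at r = r(θ,I).

Each torus is Lagrangian and lies in a level set of K₀, so it is invariant. Differentiating (2.5) with respect to p shows that along any orbit on the torus

$$\frac{d}{d\tau}\big(\theta+\partial_pu(\theta,p)\big)=\omega,$$

where τ is time. A rest point or periodic orbit would give Tω ∈ ℤᵐ for some T > 0, which is impossible. ∎

**Lemma 2.6.** *For ξ ≠ 0 near 0 and every multi-index μ, we have |∂^μK₀(ξ)| ≤ C_μ[ξ]^{a−⟨μ⟩}.*

*Proof.* Fix ξ, and put r = r(ξ) and λ = max(r,‖θ‖). If I ≠ 0, then |Eᵣ| ≤ δrᵃ and |wᵣ| ≤ rᵇ. By (c) and (e), this gives |y| ≤ Cr and |z| ≤ Crᵇ. These two bounds are trivial if I = 0. Thus [ξ] ≤ Cλ.

*Case r < ‖θ‖.* Here λ = ‖θ‖ ≤ C[ξ]. The estimate follows from (2.4), (b), (c) and |y| ≤ Cλ.

*Case r ≥ ‖θ‖.* Here λ = r. Treat λ as a constant, and introduce variables (ξ̃,r̃) by substituting (D_λξ̃, λr̃) for (ξ,r). Put ρ̃ = λ^{a−1}ρ and Ṽ = λ^{a−b}V. In these variables

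$$F=\Big(\frac{\tilde y}{\delta\tilde r^a\tilde\rho}\Big)^2+\tilde r^{-2b}\Big|\tilde z-\frac{\tilde y\tilde V}{\tilde\rho}\Big|^2,\qquad\lambda^{-a}K_0=\frac{\tilde y}{\tilde\rho}.$$

At the point under consideration r̃ = 1, and the following hold uniformly in ξ:

* ξ̃ is bounded;
* ρ̃ ≥ c, and each derivative of ρ̃ and Ṽ in (ξ̃,r̃), including order zero, is bounded, by (c) and (e);
* ∂F/∂r̃ ≤ −b, by Lemma 2.4.

Implicit differentiation of F = 1 therefore bounds each derivative of r̃(ξ̃) at this point. Hence it bounds each ξ̃-derivative of λ^{−a}K₀. This says that |∂^μK₀(ξ)| ≤ C_μλ^{a−⟨μ⟩}.

Finally, F = 1 forces |ỹ|+|z̃| ≥ c. So λ ≤ C[ξ], and λ is comparable to [ξ]. ∎

### 2.5. Equalizing the weights

The weights of each pair of conjugate variables add up to 2. So Dₛ scales the symplectic form exactly as the ordinary dilation ξ ↦ sξ does. This allows us to conjugate the two.

**Lemma 2.7.** *There is a homeomorphism Ψ of ℝ²ᵐ, fixing 0 and equal to the identity outside an arbitrarily small ball, such that:*

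* *Ψ is a C^∞ symplectomorphism of ℝ²ᵐ∖{0};*
* *Ψ(sξ) = DₛΨ(ξ) for ξ near 0 and 0 < s ≤ 1.*

*Proof.* Let β = β(|ξ|²) ∈ [0,1] be a cutoff supported in the given ball and equal to 1 near 0. Let Z be the radial field ξ·∂_ξ plus the Hamiltonian field of (1−b)β x·z. Its flow f^τ multiplies the symplectic form by e^{2τ}.

Outside the ball, Z is the radial field. Near 0 it generates the dilations Dₛ, with s = e^τ. Since β Poisson-commutes with |ξ|²,

$$Z(|\xi|^2)=2|\xi|^2+2(1-b)\beta\,(|x|^2-|z|^2)\ge2b|\xi|^2.$$

So every non-zero trajectory tends to 0 in backward time and to infinity in forward time.

For ξ ≠ 0, define Ψ(ξ) = f^{−τ}(e^τξ), where τ is so large that e^τξ lies outside the ball. This does not depend on τ. The map Ψ is smooth and symplectic, and its inverse is e^{−τ}f^τ for large τ. It is the identity outside the ball.

By construction, Ψ(e^τξ) = f^τΨ(ξ). This shows that Ψ and Ψ⁻¹ extend continuously to 0, and it gives the stated identity. ∎

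**Proof of Proposition 2.1.** Regard Ψ as a compactly supported map of 𝕋ᵐ×ℝᵐ, and put K = K₀∘Ψ. Then K is smooth away from (0,0) and equals ω·I outside a compact set.

On a small fixed closed spherical shell about 0, and for 0 < s ≤ 1,

$$s^{-a}K(s\xi)=(s^{-a}K_0\circ D_s)(\Psi(\xi)).$$

By Lemma 2.6, each derivative of the right side is bounded uniformly in s. Hence, in the Euclidean norm,

$$|D^jK(\xi)|\le C_j|\xi|^{a-j}\qquad(j\ge0).$$

Since a = 2m−1+α, the derivatives of order at most 2m−1 extend continuously by zero at the origin. The bounds for j = 2m−1 and j = 2m show that D^{2m−1}K is α-Hölder. This proves 1 and 2.

As K is C², no other orbit passes through the rest point. On its complement, Ψ conjugates the Hamiltonian fields of K and K₀. So 3 follows from Lemma 2.5. ∎

## 3. Proofs of Theorem A and Corollary C

Let m = n−1. On ℂⁿ write ζⱼ = |ζⱼ|e^{2πiφⱼ} and Jⱼ = π|ζⱼ|² for j = 0,…,m. Put

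$$S=\sum_{j=0}^m J_j,\qquad\theta_j=\varphi_j-\varphi_0,\qquad I_j=J_j/S\quad(1\le j\le m).$$

The coordinates (θ,I) identify {ζ₀⋯ζₘ ≠ 0} ⊂ ℂPᵐ with 𝕋ᵐ×Δ, where Δ is the open simplex. The function ω·I is smooth on all of ℂPᵐ.

Choose N−n disjoint closed balls Bₗ ⊂ Δ, with centres I⁽ˡ⁾. For small σ > 0 define h: ℂPᵐ → ℝ by

$$h=\omega\cdot I^{(l)}+\sigma K\big(\theta,(I-I^{(l)})/\sigma\big)\ \text{ on }\mathbb T^m\times B_l,\qquad h=\omega\cdot I\ \text{ elsewhere}.$$

The two formulas agree near 𝕋ᵐ×∂Bₗ. So h ∈ C^{2m−1,α}, and each 𝕋ᵐ×Bₗ is invariant. On that set, rescaling I turns the equations of h into those of K.

Consequently, on 𝕋ᵐ×Δ the flow of h has exactly N−n rest points and no other periodic orbit. The function h is smooth away from these points, and its Hessian vanishes at them.

**Proof of Theorem A.** For small ε > 0 put

$$H(\zeta)=S(\zeta)\big(1+\varepsilon h([\zeta])\big),\qquad\Sigma=H^{-1}(1).$$

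This is the radial graph of (1+εh)^{−1/2} over the sphere {S = 1}. It is Hopf-invariant, and it tends to the sphere in C^{2n−3,α} as ε → 0. So it is strictly convex for small ε. Its closed characteristics are the periodic orbits of H on Σ.

Near the coordinate hyperplanes, H = Σⱼ(1+εωⱼ)Jⱼ, where ω₀ = 0. So the union of these hyperplanes is invariant, and the flow on it is linear with frequencies 1+εωⱼ. For all but countably many ε, the pairwise ratios of these frequencies are irrational. Choose such an ε. The only closed orbits in this union are then the n coordinate circles, and they are irrationally elliptic.

Off the hyperplanes, (φ₀,θ; S,J₁,…,Jₘ) are canonical coordinates. Hamilton's equations become

$$\dot S=0,\qquad\dot\theta=\varepsilon\,\partial_Ih,\qquad\dot I=-\varepsilon\,\partial_\theta h,\qquad\dot\varphi_0=1+\varepsilon(h-I\cdot\partial_Ih).$$

A closed orbit therefore projects to a rest point or a periodic orbit of h in 𝕋ᵐ×Δ. So it projects to one of the N−n rest points.

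Conversely, the fibre of Σ → ℂPᵐ over each rest point is a single closed orbit. Its linearized Poincaré map is the identity, because the Hessian of h vanishes there.

The total number of closed characteristics is n+(N−n) = N. ∎

**Proof of Corollary C.** Take the Hamiltonian εh, where ε(ωⱼ−ωₗ) is irrational for all 0 ≤ j < l ≤ m. A periodic point of the time-one map lies on a periodic orbit or a rest point of the flow. In 𝕋ᵐ×Δ there are therefore exactly N−m−1 periodic points. On the complement the map is a linear rotation, whose only periodic points are the m+1 coordinate points. ∎

## 4. Proof of Theorem B

We use Clarke duality, which needs only C² regularity. Steps 1 and 2 adapt the strategy of [CGG1], which combines index recurrence, a bound on the lifetime of homology classes, and the Smith inequality. Step 4 refines the use of opposite recurrence times in [LZ].

Let H be the 2-homogeneous function with Σ = H⁻¹(½). Periods refer to the flow ẋ = J∇H(x). Below, γ ranges over the finitely many prime closed characteristics, τ_γ is the minimal period, and γᵏ is the k-th iterate. We write i and ν for the Ekeland index and nullity.

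### 4.1. Standard variational facts

On mean-zero functions u ∈ L²(ℝ/ℤ,ℝ²ⁿ), with mean-zero primitive Πu, put

$$\mathcal A(u)=-\tfrac12\int Ju\cdot\Pi u,\qquad\mathcal G(u)=\int H^*(-Ju),$$

where H* is the Fenchel transform. Let X_c be the set of rays on which 𝒜 > 0 and 𝒢/𝒜 < c. The circle acts on X_c by time shift, with finite stabilizers.

The critical circles of 𝒢/𝒜 correspond to the iterates γᵏ, and their critical values are kτ_γ. The minimum is the shortest period τ₀. We use the following facts; see [EH], [Ek, §I.7 and Ch. V], [GM], and the parallel treatment in [WHL, §3].

**(V1) Reduction.** Below any fixed level, the sets X_c are equivariantly homotopy equivalent to the sublevel sets of an invariant C¹ function f on a finite-dimensional manifold, compatibly with inclusions. The closed sublevel sets of f are compact. It has the same critical circles, and it is C² near them, with index i(γᵏ) and nullity ν(γᵏ).

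We recall why C² regularity of Σ suffices. Split u = v+w, where v consists of sufficiently many of the first positive Fourier modes. Then 𝒢−c𝒜 is uniformly convex in w. One defines f(v) as the value of c at which its minimum over w is zero. Projection to v maps the cone {𝒢 < c𝒜} onto {f < c}, with convex fibres and an equivariant section. A critical point u is continuous and nowhere zero. So the implicit function theorem in C⁰ shows that the minimizing w is C¹ in (v,c) nearby. Thus f is C² there.

**(V2) Local homology.** Let c be a critical value, and let c± denote nearby levels on either side. Then H_*(X_{c+},X_{c−};𝔽₂) is a direct sum over the γᵏ with kτ_γ = c. The summand of γᵏ lies in degrees between i(γᵏ) and i(γᵏ)+ν(γᵏ). Similarly,

$$H^{S^1}_*(X_{c+},X_{c-};\mathbb Q)=\bigoplus C_*(\gamma^k),\qquad C_q(\gamma^k)=\big(o\otimes C_{q-i(\gamma^k)}(g)\big)^{\mathbb Z_k}.$$

Here C_*(g) is the local homology of the Gromoll–Meyer germ g, which is defined on a space of dimension ν(γᵏ)−1. The generator of ℤₖ acts on the line o by (−1)^{i(γᵏ)−i(γ)}, and this sign is +1 for odd k.

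**(V3) Iteration.** If ν(γ^{pk}) = ν(γᵏ), then the two germs agree up to a positive factor, and ℤ_{pk} acts through ℤₖ.

By (V1), for regular c the integral homology of X_c is finitely generated. Also χ(X_c) = 0 by the Lefschetz theorem, because an irrational time shift has no fixed point.

### 4.2. Indices of iterates

We use Long's iteration formula ([Lo, Theorem 8.3.1]; see [W, Theorems 3.6, 3.7 and (4.2)]). It assigns to γ non-negative integers p_±, p₀, q_±, q₀, r, r_*, r₀ satisfying

$$p_-\ge1,\qquad p_-+p_0+p_++q_-+q_0+q_++r+2r_*+2r_0\le n,$$

and *angles* ϑⱼ (j ≤ r), αⱼ (j ≤ r_*), βⱼ (j ≤ r₀) in (0,1).

These data describe the blocks of a normal form of the monodromy. The normal form has the same eigenvalues on the unit circle as the monodromy, with the same geometric multiplicities. Each ϑⱼ corresponds to a plane rotation by 2πϑⱼ.

Put P = p₋+p₀ and Δ = i(γ)+n+P−r. Let eₖ be 1 for even k and 0 for odd k. Then

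$$i(\gamma^k)+n=k\Delta+2\sum_j\lceil k\vartheta_j\rceil-r-P-e_k(q_0+q_+)-2\,\#\{j:k\alpha_j\in\mathbb Z\},$$

$$\nu(\gamma^k)=p_-+2p_0+p_++e_k(q_-+2q_0+q_+)+2\,\#\{\text{angles }\vartheta:k\vartheta\in\mathbb Z\},$$

where angles of all three kinds are counted with multiplicity.

Thus i(γᵏ) = k î(γ)+O(1), where î(γ) = Δ+2Σϑⱼ. Convexity gives î(γ) > 0 and i(γᵏ)+ν(γᵏ) ≤ i(γ^{k+1}); see [W, (4.7)].

Fix an even L such that Lϑ ∈ ℤ for every rational angle ϑ of every γ. For k ∈ Lℕ, the nullity ν(γᵏ) and the parity of i(γᵏ) do not depend on k. By (V2) and (V3),

$$C_{i(\gamma^k)+s}(\gamma^k)\ \text{ is independent of }k\in L\mathbb N.\tag{4.1}$$

Call γ *essential* if C_*(γᴸ) ≠ 0.

Fix ε > 0 so small that:

* ε is less than the distance of every angle from ℤ;
* 2ε is less than τ₀ and than every positive difference of minimal periods;
* ε(2n + î(γ)/τ_γ) < ½ for every γ.

Call T *recurrent* if for every γ there is k_γ ∈ Lℕ such that |T−k_γτ_γ| < ε and k_γϑ is within ε of ℤ for every angle ϑ of γ. The critical values in [T−ε,T+ε] are then exactly the numbers k_γτ_γ.

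Let Ω be the finite set of all numbers 1/(Lτ_γ) and ϑ/τ_γ, with ϑ an angle of γ. A large T is recurrent whenever Tω is close enough to ℤ for all ω ∈ Ω. A linear flow on a torus is uniformly recurrent. Hence the recurrent times have bounded gaps.

For recurrent T, put d_γ = k_γΔ+2Σnⱼ, where nⱼ is the integer nearest to k_γϑⱼ. This number is even, and it is the integer nearest to T î(γ)/τ_γ. Consequently:

> **(∗)** If T is large and d_γ−d_{γ′} = O(1), then î(γ)/τ_γ = î(γ′)/τ_{γ′} and d_γ = d_{γ′}.

**Lemma 4.1.** *Let T be recurrent and k = k_γ.*

1. *i(γˡ) ≥ d_γ for l > k, and i(γˡ)+ν(γˡ) ≤ d_γ−1 for l ≤ k.*
2. *i(γᵏ) ≥ d_γ−2n.*
3. *ν(γ^{k−1}) = ν(γ) and i(γ^{k−1}) ≤ d_γ−2n−2.*
4. *If ν(γᵏ) = 1 and i(γᵏ) = d_γ−2, then γ is irrationally elliptic.*

*Proof.* The numbers k±1 are odd, and (k±1)ϑ ∉ ℤ for every angle ϑ. So ν(γ^{k±1}) = ν(γ), and the index formula gives

$$i(\gamma^{k+1})=d_\gamma+i(\gamma),\qquad i(\gamma^{k-1})=d_\gamma-2n-i(\gamma)-2P.$$

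Let r′, r′_*, r′₀ count the rational angles of the three kinds. Let σ be the sum of sign(kϑⱼ−nⱼ) over the irrational ϑⱼ. Then

$$i(\gamma^k)+n=d_\gamma+\sigma-r'-P-q_0-q_+-2r_*'\ge d_\gamma-n,$$

$$i(\gamma^k)+\nu(\gamma^k)+n=d_\gamma+\sigma+r'+p_0+p_++q_-+q_0+2r_0'\le d_\gamma+n-1.$$

Together with monotonicity of the indices, this proves 1–3.

In 4, the equality ν(γᵏ) = 1 forces p₋ = 1, and there are no other blocks with root-of-unity eigenvalues. The last display then gives σ = n−1. So there are n−1 irrational rotation blocks. Their eigenvalues have total geometric multiplicity 2n−2, which proves 4. ∎

### 4.3. The proof

**Step 1. For large recurrent T, the space X_{T+ε} has the 𝔽₂-homology of a sphere of dimension d−1, where d = d_γ for some γ.**

Fix C > τ₀. We first show that the inclusion X_c → X_{c+C} is null-homotopic. Normalize 𝒜 = 1, let u₀ be a minimizer, and put ℓ = c/(c+C).

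First speed up the loop Πu until it is traversed in time ℓ and then rests. Next, for 0 ≤ s ≤ 1, traverse √(1−s)·Πu in time ℓ, followed by a translate of √s·Πu₀ in time 1−ℓ. Throughout, 𝒜 = 1. During the first stage 𝒢 ≤ 𝒢(u)/ℓ < c+C. During the second,

$$\mathcal G=(1-s)\frac{\mathcal G(u)}{\ell}+s\frac{\tau_0}{1-\ell}<c+C.$$

The endpoint does not depend on u, so this is a null-homotopy.

Now let c = T+ε, and suppose that the reduced homology H̃_q(X_c;𝔽₂) is non-zero. Choose regular values c₁ ∈ (c−2C,c−C) and c₂ ∈ (c+C,c+2C). The null-homotopies and the exact sequences of pairs give

$$H_q(X_c,X_{c_1})\ne0,\qquad H_{q+1}(X_{c_2},X_c)\ne0.$$

Every iterate γˡ with period in (c₁,c₂) has l = k_γ+O(1), and hence index d_γ+O(1). By (V2) and Lemma 4.1(1), there are γ and γ′ with

$$d_\gamma-O(1)\le q\le d_\gamma-1,\qquad d_{\gamma'}\le q+1\le d_{\gamma'}+O(1).$$

By (∗), d_γ = d_{γ′}. So q = d_γ−1, which is odd. Since χ(X_c) = 0, the reduced homology has total dimension one.

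**Step 2. For every regular c > τ₀, the space X_c is a rational homology sphere of odd dimension.**

The map u ↦ u(2ʲ·) identifies X_c with the fixed set of the cyclic group of order 2ʲ in X_{2ʲc}. The Smith inequality [Br, Ch. III], applied to the model (V1), gives

$$\dim H_*(X_c;\mathbb F_2)\le\dim H_*(X_{2^jc};\mathbb F_2).$$

We may move c within an interval of regular values. Since recurrent times have bounded gaps, we can arrange that 2ʲc = T+ε with T large and recurrent. By Step 1, the total 𝔽₂-Betti number of X_c is at most 2. The same then holds over ℚ. As X_c is non-empty and χ(X_c) = 0, the claim follows.

Write the dimension of this sphere as 2M(c)−1, and put M(c) = 0 for c < τ₀. In the notation of Step 1, 2M(T+ε) = d. Since the stabilizers are finite, the Gysin sequence gives

$$H^*_{S^1}(X_c;\mathbb Q)=\mathbb Q[e]/(e^{M(c)}),$$

where e is the Euler class. The restriction maps are onto, so M is non-decreasing.

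At a critical value c, the set X_{c+} deforms equivariantly into the union of X_{c−} and disjoint tubes around the critical circles. The class e vanishes rationally on the tubes. Hence M(c+) ≤ M(c−)+1, and so

$$\bigoplus_{k\tau_\gamma=c}C_*(\gamma^k)=\begin{cases}\mathbb Q\text{ in degree }2M(c-)&\text{if }M\text{ jumps at }c,\\0&\text{otherwise.}\end{cases}\tag{4.2}$$

**Step 3. There are exactly n essential orbits, and they satisfy part 1 of Theorem B.**

Let T be large and recurrent, let γ₀ have period τ₀, and put k = k_{γ₀}. The germ of γ₀ has a strict minimum. By Lemma 4.1(3) and (V3), so does the germ of γ₀^{k−1}. Since k−1 is odd, C_*(γ₀^{k−1}) is ℚ in degree i(γ₀^{k−1}).

By the choice of ε, there is no critical value in ((k−1)τ₀, T−ε]. So (4.2) gives

$$2M(T-\varepsilon)=i(\gamma_0^{k-1})+2\le d_{\gamma_0}-2n.$$

The left side is d+O(1), and the middle term is d_{γ₀}+O(1). Thus d_{γ₀} = d by (∗). It follows that M jumps at least n times in (T−ε,T+ε).

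By (4.1) and (4.2), these jumps correspond bijectively to the essential orbits. For essential γ, the group C_*(γ^{k_γ}) is one-dimensional and has degree d+O(1). So d_γ = d, and by (∗) all essential orbits have the same ratio î(γ)/τ_γ.

By (V2) and Lemma 4.1, these degrees lie in [d−2n,d−2]. By (4.2) they are even and distinct. So there are exactly n essential orbits γ₁,…,γₙ. In order of increasing k_γτ_γ, the degrees are

$$d-2n,\ d-2n+2,\ \dots,\ d-2.\tag{4.3}$$

If τⱼ/τₗ were rational for some j ≠ l, then kτⱼ = k′τₗ for some k, k′ ∈ Lℕ. This contradicts (4.1) and (4.2).

The ratios of the mean indices are therefore irrational too, so at most one î(γⱼ) is rational. A hyperbolic orbit has no angles, so its mean index is an integer. This proves part 1.

**Step 4. At least ϱ essential orbits are irrationally elliptic.**

Let 𝔤 be the real vector space of ℚ-linear maps ξ: span_ℚ Ω → ℝ. Define linear functionals on 𝔤 by

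$$\ell_j(\xi)=\tau_j\,\xi(1/\tau_j),\qquad j=1,\dots,n.$$

By Step 3 they are pairwise distinct, and they span a space of dimension ϱ ≥ 2. So their convex hull has at least ϱ vertices.

Let ℓⱼ be a vertex. Choose a small ξ with ℓⱼ(ξ) < ℓₗ(ξ) for all l ≠ j. By Kronecker's theorem, there is a sequence T → ∞ with Tω → ξ(ω) mod 1 for all ω ∈ Ω. These times are eventually recurrent, and

$$k_{\gamma_l}\tau_l-T\to-\ell_l(\xi).$$

So γⱼ comes last in (4.3) at these times. Using −ξ instead, we obtain recurrent times at which γⱼ comes first.

By (4.1), for k ∈ Lℕ the degree of C_*(γⱼᵏ) is i(γⱼᵏ)+s. Here s is independent of k and satisfies 0 ≤ s ≤ ν−1, where ν = ν(γⱼᴸ).

* When γⱼ comes last, i+s = d−2 and i+ν ≤ d−1. Hence s = ν−1.
* When γⱼ comes first, i+s = d−2n and i ≥ d−2n. Hence s = 0.

So ν = 1, and i = d−2 when γⱼ comes last. By Lemma 4.1(4), γⱼ is irrationally elliptic. This proves Theorem B, and with it the Main Theorem. ∎

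## References

* **[Br]** G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.
* **[CGG1]** E. Çineli, V. Ginzburg, B. Gürel, *Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures*, arXiv:2410.13093.
* **[CGG2]** E. Çineli, V. Ginzburg, B. Gürel, *On the Hofer–Zehnder conjecture for Reeb flows without symmetry*, arXiv:2611.17542.
* **[CGGM]** E. Çineli, V. Ginzburg, B. Gürel, M. Mazzucchelli, *Invariant sets and hyperbolic closed Reeb orbits*, arXiv:2309.04576.
* **[DQ]** H. Duan, Z. Qi, *Stability of closed characteristics and invariant sets on star-shaped hypersurfaces*, arXiv:2607.15546.
* **[Ek]** I. Ekeland, *Convexity Methods in Hamiltonian Mechanics*, Springer, 1990.
* **[EH]** I. Ekeland, H. Hofer, *Convex Hamiltonian energy surfaces and their periodic trajectories*, Comm. Math. Phys. 113 (1987).
* **[GM]** D. Gromoll, W. Meyer, *On differentiable functions with isolated critical points*, Topology 8 (1969).
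* **[HWZ]** H. Hofer, K. Wysocki, E. Zehnder, *The dynamics on three-dimensional strictly convex energy surfaces*, Ann. of Math. 148 (1998).
* **[LLW]** X. Li, H. Liu, W. Wang, *Two irrationally elliptic closed orbits of Reeb flows on the boundary of star-shaped domain in ℝ²ⁿ*, arXiv:2510.06597.
* **[Lo]** Y. Long, *Index Theory for Symplectic Paths with Applications*, Birkhäuser, 2002.
* **[LZ]** Y. Long, C. Zhu, *Closed characteristics on compact convex hypersurfaces in ℝ²ⁿ*, Ann. of Math. 155 (2002).
* **[Rü]** H. Rüssmann, *On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus*, Lecture Notes in Physics 38, Springer, 1975.
* **[Sh]** E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).
* **[St]** W. Stepanoff, *Sur une extension du théorème ergodique*, Compositio Math. 3 (1936).
* **[W]** W. Wang, *Existence of closed characteristics on compact convex hypersurfaces in ℝ²ⁿ*, Calc. Var. PDE 55 (2016). Numbering follows the arXiv version of December 2011.
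* **[WHL]** W. Wang, X. Hu, Y. Long, *Resonance identity, stability, and multiplicity of closed characteristics on compact convex hypersurfaces*, Duke Math. J. 139 (2007). Numbering follows arXiv:math/0701608.
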